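\documentclass[a4paper,11pt,reqno]{amsart}

\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[T1]{fontenc}
\usepackage{geometry}
\usepackage[hidelinks]{hyperref}

\title{Big mapping class groups and Property (T)}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\F}{\mathbb{F}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\norm}[1]{\|#1\|}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\PMap}{PMap}
\DeclareMathOperator{\Int}{int}

\theoremstyle{plain}
\newtheorem{fact}{Fact}[section]
\newtheorem{theorem}[fact]{Theorem}
\newtheorem{lem}[fact]{Lemma}
\newtheorem{prop}[fact]{Proposition}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{cor*}{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[fact]{Definition}
\newtheorem*{question*}{Question}

\begin{document}

\begin{abstract}
We determine which surfaces of infinite type have a pure mapping class group with Kazhdan's Property~(T): they are the Loch Ness monster and the surfaces obtained from it by deleting a closed discrete set. We also prove that if $\Sigma$ has finite type and $C\subseteq\Sigma$ is a Cantor set, then $\Map(\Sigma\setminus C)$ has Property~(T) exactly when $\Map(\Sigma)$ does. In particular, the mapping class group of the plane minus a Cantor set is a Kazhdan group.

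In all the positive cases the Kazhdan set is finite. For the punctured Loch Ness monsters we find a free subgroup of rank two on which every unitary representation without invariant vectors embeds in a multiple of the regular representation. The proof adapts a method of Ibarluc\'ia for Roelcke precompact groups. We assemble the surface from independent pieces permuted by a free group, and we show that this topological independence forces orthogonality in all unitary representations.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

This paper studies Property~(T) for mapping class groups of surfaces of infinite type, often called \emph{big} mapping class groups. In finite type, whether mapping class groups are Kazhdan is a classical question; see Ivanov's list \cite{Iva}. In infinite type the groups are Polish and not locally compact, and the question makes equally good sense. We answer it for all pure mapping class groups, and for the full mapping class groups of some of the most studied surfaces.

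\subsection*{Background}
Bekka \cite{Bek} proved that the unitary group of a separable Hilbert space has Property~(T). Tsankov \cite{Tsa} and Evans--Tsankov \cite{ET} did the same for oligomorphic permutation groups. Both results were subsumed by the theorem of Ibarluc\'ia \cite{Iba} that every Roelcke precompact Polish group is Kazhdan. Outside that class, Barritault, Jahel and Joseph \cite{BJJ} treated the isometry group of the rational Urysohn space, using orthogonality relations between spaces of fixed vectors.

Big mapping class groups are never Roelcke precompact. Indeed, intersection numbers distinguish infinitely many double cosets of the stabilizer of a curve. Mann and Rafi \cite{MR} showed that some of these groups are nevertheless coarsely bounded. This gives fixed points for affine isometric actions on Hilbert spaces, but for Polish groups it does not imply Property~(T), as Pestov showed \cite{Pes}. Other big mapping class groups are far from bounded. That of the plane minus a Cantor set acts with unbounded orbits on a hyperbolic graph and has an infinite-dimensional space of non-trivial quasimorphisms, by work of Bavard \cite{Bav}.

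On the negative side, Aramayona, Patel and Vlamis \cite{APV} proved that the pure mapping class group maps continuously onto $\Z$ when the surface has at least two non-planar ends. To our knowledge, no big mapping class group was previously known to have Property~(T).

\subsection*{Results and examples}
Unless a boundary is mentioned, surfaces are connected, orientable and boundaryless. We write $\Map(S)$ for the mapping class group of $S$, and $\PMap(S)$ for the subgroup fixing every end. The \emph{Loch Ness monster} is the surface with one end and infinite genus.

\begin{thmA}
For a surface $S$ of infinite type, the following are equivalent.
\begin{enumerate}
\item $\PMap(S)$ has Property~(T).
\item $S$ has exactly one non-planar end, and all its other ends are isolated. Equivalently, $S$ is the complement of a closed discrete set (possibly empty) in the Loch Ness monster.
\item $\PMap(S)$ has a free subgroup $F$ of rank two such that every unitary representation of $\PMap(S)$ without non-zero invariant vectors embeds, after restriction to $F$, in a multiple of the regular representation of $F$.
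\end{enumerate}
\end{thmA}

In (3), a free basis of $F$ is a Kazhdan set with constant $\sqrt{2-\sqrt3}$, whatever the number of punctures.

\begin{cor*}
Let $S$ be a surface of infinite type with finitely many ends. Then $\Map(S)$ has Property~(T) if and only if exactly one end of $S$ is non-planar.
\end{cor*}

By Theorem~A, the pure mapping class group of the complement of a Cantor set in a surface of finite type is never Kazhdan. The full group behaves differently.

\begin{thmB}
Let $\Sigma$ be a surface of finite type and $C\subseteq\Sigma$ a Cantor set. The kernel of the forgetful homomorphism $\Map(\Sigma\setminus C)\to\Map(\Sigma)$ has a finite Kazhdan set. Consequently, $\Map(\Sigma\setminus C)$ has Property~(T) if and only if $\Map(\Sigma)$ does.
\end{thmB}

Thus $\Map(\R^2\setminus C)$ and $\Map(S^2\setminus C)$ are Kazhdan groups. When $\Sigma$ has genus at most two, Theorem~B gives a complete answer (see Section~\ref{s:special}). In higher genus it reduces the problem to the finite type question, which we do not address. We also leave open the case of full mapping class groups with more general end spaces.

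\begin{question*}
Which end spaces give rise to Kazhdan groups $\Map(S)$? Is every coarsely bounded big mapping class group Kazhdan?
\end{question*}

\subsection*{Main ideas}
Our strategy comes from \cite{Iba}. There, an $\aleph_0$-categorical structure is rebuilt as a union of independent copies of itself (a \emph{cairn}) permuted by a free group. Categoricity identifies the union with the original structure, and model-theoretic stability turns independence into orthogonality. For us the classification of surfaces will play the part of categoricity. Stability is not available, and we need a replacement.

The unpunctured Loch Ness monster $L$ shows how this works. Let $G=\Map(L)$ and let $\pi$ be a unitary representation of $G$ without invariant vectors. Given a compact subsurface $A$ with connected boundary, let $H_A$ be the space of vectors fixed by the classes supported outside $A$. The union of these spaces is dense. We claim:

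\smallskip
\begin{itemize}[leftmargin=15pt]
\item[]\emph{If $A$ and $A'$ are disjoint, then $H_A\perp H_{A'}$.}
\end{itemize}
\smallskip

\noindent Indeed, there are classes $g_j$ supported outside $A'$ that send $A$ to infinity. For $\xi\in H_A$, any weak cluster point of $\pi(g_j)\xi$ is fixed by all compactly supported classes, so it is zero. But $\langle\pi(g_j)\xi,\xi'\rangle=\langle\xi,\xi'\rangle$ for all $\xi'\in H_{A'}$, and the claim follows. Now $L$ carries a properly discontinuous action of a free group $\F$ of rank two, since it is a regular cover of a closed surface with deck group $\F\times\Z$. By the claim, a dense set of vectors has finitely supported matrix coefficients on $\F$. This gives (3).

Punctures spoil both halves of this argument. First, a subsurface containing a puncture cannot be sent to infinity. At best it degenerates to a system of rays issuing from the punctures. We show that a vector fixed by the classes supported off suitable rays is already invariant (Sections~\ref{s:graphs} and~\ref{s:pure}). Second, a properly discontinuous action of $\F$ cannot fix a puncture. So we build the surface anew from a ribbon graph with an $\F$-action, in which the punctures are fixed vertices of infinite valence (Section~\ref{s:cairn}).

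For Theorem~B, proved in Section~\ref{s:cantor}, the pieces are disks meeting the Cantor set. A free group that permutes disjoint disks controls the distance to the vectors fixed by the group of one disk. Finitely many such groups generate the kernel, and the projections onto their fixed spaces commute.

Two other ingredients have a history. Recovering projections as weak limits of group elements is a device of Ol'shanskii \cite{Ols}. Deducing Property~(T) from the angles between fixed spaces of generating subgroups goes back to Dymara--Januszkiewicz \cite{DJ} and Ershov--Jaikin-Zapirain \cite{EJ}.

\noindent\hrulefill

\section{Preliminaries on fixed vectors and surfaces}

\subsection{Kazhdan sets and free groups}
Representations are unitary and strongly continuous. A compact subset $Q$ of a topological group $G$ is a \emph{Kazhdan set} if there is $\epsilon>0$ such that
$$\max_{g\in Q}\norm{\pi(g)\xi-\xi}\geq\epsilon\norm{\xi}$$
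for all vectors $\xi$ of all representations $\pi$ without non-zero invariant vectors. The group has \emph{Property~(T)} if it has a Kazhdan set. This property passes to continuous homomorphic images. By inducing representations, one sees that it also passes to open subgroups of finite index.

\begin{fact}[{\cite[Proposition~1.7.6 and Remark~1.7.9]{BHV}}]\label{f:ext}
Let $N$ be a closed normal subgroup of a Polish group $G$. If $N$ and $G/N$ have finite Kazhdan sets, then so does $G$.
\end{fact}

Let $\F$ be the free group on $a,b$, and put $\kappa=\sqrt{2-\sqrt3}$. We call a representation of $\F$ \emph{subregular} if it embeds in a multiple of the regular representation $\lambda$.

\begin{fact}\label{f:reg}
Let $\pi$ be a representation of $\F$.
\begin{enumerate}
\item If $\pi$ is subregular, then $\max_{g\in\{a,b\}}\norm{\pi(g)\xi-\xi}\geq\kappa\norm{\xi}$ for every $\xi$.
\item If the function $w\mapsto\langle\pi(w)\xi,\xi\rangle$ is finitely supported for a dense set of vectors $\xi$, then $\pi$ is subregular.
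\end{enumerate}
\end{fact}

The first item follows from Kesten's formula $\norm{\lambda(a)+\lambda(a)^*+\lambda(b)+\lambda(b)^*}=2\sqrt3$ \cite{Kes}. The second holds because a finitely supported positive definite function is a coefficient of $\lambda$ \cite[\S13.8]{Dix}, and a closed span of subregular subrepresentations is subregular.

We fix an orientation-preserving action of $\F$ on the circle $\T$ as a Fuchsian Schottky group. Its limit set $\Lambda$ is a Cantor set, and the action on $\T\setminus\Lambda$ is free and properly discontinuous. For every compact $K\subseteq\T\setminus\Lambda$, both the diameter of $wK$ and its distance to $\Lambda$ tend to $0$ as $w\to\infty$ in $\F$.

\subsection{Fixed vectors}
Let $\pi$ be a representation of $G$ on $H$. For a subgroup $U\leq G$, we denote by $H^U$ the space of $U$-fixed vectors and by $P_U$ the projection onto it. If $U$ and $V$ commute, then so do $P_U$ and $P_V$. A net of subgroups \emph{tends to $1$} if it is eventually contained in each identity neighbourhood.

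\begin{lem}\label{l:mautner}
\begin{enumerate}
\item If the subgroups $U_i$ tend to $1$, then $P_{U_i}\to1$ strongly.
\item (Mautner's lemma) Let $R\leq G$ and $g\in G$. If $1$ lies in the closure of $\{hgh^{-1}:h\in R\}$, then $g$ fixes every vector of $H^R$.
\end{enumerate}
\end{lem}
\begin{proof}
For (1), recall that $P_U\xi$ lies in the closed convex hull of $\pi(U)\xi$. For (2), note that $\norm{\pi(g)\xi-\xi}=\norm{\pi(hgh^{-1})\xi-\xi}$ for $\xi\in H^R$ and $h\in R$.
\end{proof}

The next lemma is our substitute for stability.

\begin{lem}\label{l:criterion}
Let $U,V,R$ be subgroups of $G$. Suppose that:
\begin{enumerate}[label=(\roman*)]
\item every finite subset of $R$ is contained in $gUg^{-1}$ for some $g\in V$;
\item $H^R\subseteq H^U\cap H^V$.
\end{enumerate}
Then $P_VP_U=P_UP_V=P_R$.
\end{lem}
\begin{proof}
Let $\xi\in H^U$. For each finite $E\subseteq R$ choose $g_E\in V$ as in (i), so that $\pi(g_E)\xi$ is fixed by $E$. Let $\eta$ be a weak cluster point of this net. Then $\eta\in H^R\subseteq H^V$. Since $P_V\pi(g_E)\xi=P_V\xi$ for all $E$, we get $P_V\xi=P_V\eta=\eta\in H^R$. Hence $P_VP_U=P_RP_VP_U$, which equals $P_R$ by (ii). Taking adjoints gives the other identity.
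\end{proof}

\subsection{Mapping class groups}
Homeomorphisms preserve orientation, and embedded arcs, graphs and subsurfaces are tame. For $S$ of infinite type, $\Map(S)$ is a Polish group. The pointwise stabilizers of finite sets of isotopy classes of simple closed curves form a basis of identity neighbourhoods; see the survey \cite{AV}. By the classification of surfaces \cite{Ric}, $S$ is determined by its genus, its space of ends and its subspace of non-planar ends.

We use the following standard facts about compact connected oriented surfaces, possibly with boundary and with finitely many marked interior points; see \cite[\S1.3 and \S4.2]{FM}. Here mapping classes fix the boundary and the marked points pointwise, and $T_c$ denotes the Dehn twist about $c$.

\begin{itemize}[leftmargin=15pt]
\item \emph{Change of coordinates.} Suppose two such surfaces have the same Euler characteristic and the same number of marked points. Then every orientation-preserving homeomorphism between their boundaries extends to the surfaces, with any prescribed bijection of the marked points. In particular, two non-separating arcs with the same endpoints on the boundary differ by a mapping class.
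\item \emph{Non-separating arcs.} In positive genus, any two boundary points are joined by a non-separating arc, and cutting along it lowers the genus by at most one. So in genus greater than $n$, any $n$ disjoint pairs of boundary points can be joined by disjoint arcs whose complement is connected and has positive genus. The arcs can be chosen to avoid the marked points.
\item \emph{The Birman sequence.} Forgetting a marked point $x$ induces a surjection of mapping class groups. Its kernel consists of the pushes of $x$ along loops avoiding the other marked points. The push along a simple loop is $T_cT_{c'}^{-1}$, where $c$ and $c'$ bound an annular neighbourhood of the loop.
\end{itemize}

\noindent\hrulefill

\section{Graphs and rays in the Loch Ness monster}\label{s:graphs}

This section is purely topological. Let $L$ be the Loch Ness monster, let $X\subseteq L$ be closed and discrete, and put $G=\PMap(L\setminus X)$. We view elements of $G$ as isotopy classes, relative to $X$, of homeomorphisms of $L$ fixing $X$ pointwise. Supports are taken in $L$. Curves and boundaries of subsurfaces avoid $X$. Note that $L$ is exhausted by compact subsurfaces with connected boundary.

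\begin{lem}\label{l:homog}
Let $A\subseteq L$ be a compact subsurface, not necessarily connected, and let $\phi\colon A\to L$ be an orientation-preserving embedding. Suppose that $A$ and $\phi(A)$ have connected complements, that $\phi(A)\cap X=A\cap X$, and that $\phi$ fixes this set pointwise. Then $\phi$ extends to a compactly supported homeomorphism of $L$ fixing $X$ pointwise.
\end{lem}
\begin{proof}
Take a compact subsurface $B$ with connected boundary that contains $A\cup\phi(A)$ in its interior. If $B$ is large enough, then $B\setminus\Int A$ and $B\setminus\Int\phi(A)$ are connected. They have the same Euler characteristic and contain the same points of $X$. Apply change of coordinates to the boundary map given by $\phi$ on $\partial A$ and by the identity on $\partial B$.
\end{proof}

Applying the lemma to restrictions of homeomorphisms of $L$, we see that the compactly supported classes are dense in $G$. This is a case of a theorem of Patel and Vlamis \cite{PV}.

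By a \emph{graph} we mean a finite graph $\Gamma$ embedded in $L$ such that $\Gamma\cap X$ consists of vertices. Its regular neighbourhoods are chosen to contain no further point of $X$. Let $V_\Gamma\leq G$ be the group of classes of homeomorphisms that are the identity near $\Gamma$. It depends only on the isotopy class, relative to $X$, of a regular neighbourhood of $\Gamma$. Moreover, $gV_\Gamma g^{-1}=V_{g\Gamma}$.

\begin{defin}
Two graphs $\Gamma$ and $\Delta$ are \emph{independent} if:
\begin{enumerate}
\item $\Gamma\cap\Delta=\Gamma\cap X=\Delta\cap X$;
\item at each point of $\Gamma\cap\Delta$ both graphs have half-edges, and those of $\Gamma$ are consecutive in the cyclic order of the half-edges of $\Gamma\cup\Delta$;
\item $L\setminus(\Gamma\cup\Delta)$ is connected.
\end{enumerate}
\end{defin}

\begin{defin}
A \emph{ray system} is a union $r=r_1\cup\dots\cup r_n$ of $n\geq0$ disjoint properly embedded rays, where $r_i$ meets $X$ exactly at its origin $x_i$. We require an exhaustion $B_0\subseteq B_1\subseteq\cdots$ of $L$ by compact subsurfaces with connected boundary, each in the interior of the next, such that:
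\begin{enumerate}
\item each $x_i$ lies in $B_0$, and each $r_i$ crosses each $\partial B_j$ exactly once;
\item $B_0\setminus r$ and all the surfaces $(B_{j+1}\setminus\Int B_j)\setminus r$ are connected and have positive genus.
\end{enumerate}
We denote by $R(r)\leq G$ the group of classes of homeomorphisms with compact support in $L\setminus r$.
\end{defin}

Let us call a simple closed curve $c$ a \emph{crossing curve} for $r$ if it meets $r$ in a single point, transversally, and $B_j\setminus(r\cup c)$ is connected for all large $j$.

\begin{prop}\label{p:rays}
Let $r$ be a ray system.
\begin{enumerate}
\item If $c$ is a crossing curve, then $T_c$ has a sequence of $R(r)$-conjugates tending to $1$.
\item The group $R(r)$ and the twists about crossing curves generate a dense subgroup of $G$.
\end{enumerate}
\end{prop}
\begin{proof}
(1) Say $c$ crosses $r_i$. Cut $B_{j+1}\setminus\Int B_j$ along $r$, and join the two sides of $r_i$ by a non-separating arc. This produces a crossing curve $c_j$ lying outside $B_j$. Hence $T_{c_j}\to1$.

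Slide the intersection point of $c_j$ along $r_i$ until it agrees with that of $c$. For large $k$, the two curves then become non-separating arcs with the same endpoints in the surface obtained by cutting $B_k$ along $r$. By change of coordinates, some element of $R(r)$ sends $c$ to a curve isotopic to $c_j$. It conjugates $T_c$ to $T_{c_j}$.

(2) Fix $j$. For $0\leq k\leq n$, let $Y_k$ be obtained from $B_j$ by removing thin neighbourhoods of $r_{k+1},\dots,r_n$. Let $G_k\leq G$ be the group of classes supported in $Y_k$. Then $G_0\leq R(r)$, and $G_n$ consists of all classes supported in $B_j$. Since compactly supported classes are dense, it suffices to show that $G_k$ is generated by $G_{k-1}$ and one twist about a crossing curve.

Once $x_k$ is forgotten, $Y_{k-1}$ is isotopic to $Y_k$. So, by the Birman sequence, $G_k$ is generated by $G_{k-1}$ and the pushes of $x_k$ along loops in $Y_k\setminus(X\setminus\{x_k\})$. The genus being positive, the fundamental group of this surface at $x_k$ is generated by the simple loops that meet $r_k$ only at $x_k$ and do not separate $Y_k\setminus r_k$. In $Y_{k-1}$ these loops become non-separating arcs, which we may take with common endpoints. Up to orientation, they therefore form a single $G_{k-1}$-orbit, and $G_k$ is generated by $G_{k-1}$ and the push along any one of them.

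Choose such a loop that meets $r$ only at $x_k$ and does not separate $B_j\setminus r$. One boundary component of a thin annulus around it is a crossing curve $c$. The other one, $c'$, is disjoint from $r$. The push is $(T_cT_{c'}^{-1})^{\pm1}$ and $T_{c'}\in G_0$, which completes the proof.
\end{proof}

\begin{prop}\label{p:push}
Let $\Gamma$ and $\Delta$ be independent graphs. There is a ray system $r$ such that every finite subset of $R(r)$ is contained in $gV_\Gamma g^{-1}$ for some $g\in V_\Delta$.
\end{prop}
\begin{proof}
Write $\Gamma\cap\Delta=\{x_1,\dots,x_n\}$. Near $x_i$, the half-edges of $\Gamma$ and those of $\Delta$ lie in two disjoint sectors. In each sector, detach the half-edges from $x_i$, attach them to a new vertex, and join this vertex to $x_i$ by one edge. The regular neighbourhoods of $\Gamma$, $\Delta$ and $\Gamma\cup\Delta$ are unchanged up to isotopy. So we may assume that each $x_i$ is a leaf of both graphs, adjacent only to vertices outside $X$.

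Let $\sigma_i$ be a short initial segment of the edge of $\Gamma$ at $x_i$. Choose $B_0$ so large that the complement in $B_0$ of a regular neighbourhood of $\Delta\cup\bigcup_i\sigma_i$ is connected and has genus greater than $n$. Extend $B_0$ to an exhaustion in which every $B_{j+1}\setminus\Int B_j$ has genus greater than $n$. Using non-separating arcs, prolong the $\sigma_i$ to $\partial B_0$ and then across each $B_{j+1}\setminus\Int B_j$. We obtain a ray system $r$ that meets $\Delta$ only at the $x_i$, and for which every $B_j\setminus(r\cup\Delta)$ is connected.

Given $j$, we build a copy $\Gamma_j$ of $\Gamma$ with $\Gamma_j\cap B_j=r\cap B_j$. For each vertex of $\Gamma$ outside $X$, take a small disk in $L\setminus(B_j\cup X)$. Mark points on its boundary according to the cyclic order of the half-edges at that vertex. Pair up these points and the points $r_i\cap\partial B_j$ as the edges of $\Gamma$ prescribe. Since $L\setminus B_j$ has infinite genus, we can join the pairs by disjoint arcs, outside $B_j$ and the small disks, leaving the complement connected. Coning off inside the small disks gives $\Gamma_j$.

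The complement of $\Gamma_j\cup\Delta$ is connected, because its parts inside and outside $B_j$ are connected and adjacent. The natural isomorphism $\Gamma\cup\Delta\to\Gamma_j\cup\Delta$ preserves cyclic orders, and the two graphs coincide near $\Delta$. Hence it extends to an orientation-preserving homeomorphism of regular neighbourhoods that is the identity near $\Delta$. Lemma~\ref{l:homog} gives $g_j\in V_\Delta$ with $g_jV_\Gamma g_j^{-1}=V_{\Gamma_j}$.

Finally, any finite subset of $R(r)$ is supported in a compact subset of $\Int B_j\setminus r$ for some $j$. It is then contained in $V_{\Gamma_j}$.
\end{proof}

\noindent\hrulefill

\section{A cairn of ribbon graphs}\label{s:cairn}

We now construct the action of the free group. Following \cite{Iba}, we do not look for it inside a given object. We build a new surface that carries the action, and identify that surface afterwards.

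\begin{theorem}\label{t:cairn}
Let $L$, $X$ and $G$ be as in Section~\ref{s:graphs}. There are an action of $\F$ on $L$ by homeomorphisms fixing $X$ pointwise, and a family $\mathcal C$ of graphs directed by inclusion, such that:
\begin{enumerate}
\item the subgroups $V_\Gamma$, $\Gamma\in\mathcal C$, tend to $1$ in $G$;
\item for each $\Gamma\in\mathcal C$, the graphs $\Gamma$ and $w\Gamma$ are independent for all but finitely many $w\in\F$.
\end{enumerate}
\end{theorem}
\begin{proof}
\emph{The graph.} Let $\F$ act on the countable set $\mathcal V=\F\sqcup X$, by left translation on $\F$ and trivially on $X$. Let it act diagonally on $Z=\mathcal V\times\T$, a disjoint union of circles. The action is free on the dense open subset $\Omega=\mathcal V\times(\T\setminus\Lambda)$.

Orbits are countable, and non-empty open subsets of $\Omega$ are not. So we can choose inductively a sequence $(y_k,z_k)\in\Omega\times\Omega$ that is dense in $Z\times Z$, with all the points $y_k,z_k$ in distinct orbits. Let $\mathcal G$ be the graph with vertex set $\mathcal V$ and with one edge for each $(w,k)$, whose two half-edges are $wy_k$ and $wz_k$. Here a half-edge $(v,t)\in Z$ is attached to the vertex $v$. The half-edges at each vertex are cyclically ordered by $\T$, and $\F$ acts on $\mathcal G$ preserving these orders.

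\emph{The surface.} Blow up each of the points $wy_k,wz_k$ to an interval, as in Denjoy's construction. The result is again a union of circles indexed by $\mathcal V$. The group $\F$ acts on it, affinely on the inserted intervals. Cone off each circle to a disk, and delete from the boundary of the disk everything except the interiors of the inserted intervals. For each edge $(w,k)$, glue a band $[0,1]\times(0,1)$ affinely to the two corresponding open intervals, compatibly with the orientations.

We obtain an oriented surface $L'$ without boundary. The group $\F$ acts on $L'$, by coning on the disks and by permuting the bands. We identify each vertex with the centre of its disk. We draw each edge as the core of its band, prolonged by two radii. Then $X$ is a closed discrete subset of $L'$, fixed pointwise by $\F$.

\emph{Finite subgraphs do not separate.} Let $\Gamma$ be a finite subgraph of $\mathcal G$, possibly empty. It cuts the open disks into pieces, each of which corresponds to a non-empty open subset of $Z$. By density of the pairs $(y_k,z_k)$, any two pieces are joined by a band whose edge is not in $\Gamma$. Every point of a band that is not on $\Gamma$ can be joined to some piece without meeting $\Gamma$. Hence $L'\setminus\Gamma$ is connected. In particular, $L'$ and $\mathcal G$ are connected.

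\emph{Identification.} Let $\mathcal C$ be the family of finite connected subgraphs with at least one edge. For $\Gamma\in\mathcal C$, the disks and bands of $\Gamma$ form an open regular neighbourhood $N(\Gamma)$, and these neighbourhoods exhaust $L'$. So every compact set lies in a compact regular neighbourhood of some $\Gamma\in\mathcal C$, and the complement of that neighbourhood is connected. Thus $L'$ has one end. Its first homology is that of $\mathcal G$, which has infinite rank, so its genus is infinite. By the classification of surfaces, $L'\setminus X$ is homeomorphic to $L\setminus X$. We may therefore identify $(L',X)$ with $(L,X)$.

A curve in $N(\Gamma)\setminus X$ can be isotoped, avoiding $X$, into any neighbourhood of $\Gamma$. It is therefore fixed by $V_\Gamma$. This proves (1).

\emph{Independence.} Fix $\Gamma\in\mathcal C$. For $x\in\Gamma\cap X$, let $K_x\subseteq\T\setminus\Lambda$ be the finite non-empty set of half-edges of $\Gamma$ at $x$. For all but finitely many $w$, the graphs $\Gamma$ and $w\Gamma$ have no common vertex outside $X$. Also, for all but finitely many $w$, each $wK_x$ lies in a short arc near $\Lambda$ that is disjoint from $K_x$. For such $w$ the two graphs share no edge, and the first two conditions of independence hold. The third holds because $\Gamma\cup w\Gamma$ is a finite subgraph of $\mathcal G$.
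\end{proof}

\noindent\hrulefill

\section{Property (T) for pure mapping class groups}\label{s:pure}

\subsection{Independent graphs give orthogonal subspaces}
We keep the notation of Section~\ref{s:graphs}. Given a representation of $G$ on $H$, we write $P_\Gamma$ for $P_{V_\Gamma}$.

\begin{prop}\label{p:orth}
If $\Gamma$ and $\Delta$ are independent graphs, then $P_\Gamma P_\Delta=P_G$ in every representation of $G$.
\end{prop}
\begin{proof}
Let $r$ be the ray system of Proposition~\ref{p:push}, and put $R=R(r)$. By Proposition~\ref{p:rays}(1) and Mautner's lemma, a vector fixed by $R$ is fixed by the twists about all crossing curves. By Proposition~\ref{p:rays}(2), it is then fixed by $G$. So $H^R=H^G$, and Lemma~\ref{l:criterion} applies with $U=V_\Gamma$ and $V=V_\Delta$.
\end{proof}

\begin{theorem}\label{t:positive}
The action of Theorem~\ref{t:cairn} embeds $\F$ in $G$. Every representation of $G$ without non-zero invariant vectors is subregular on $\F$. In particular, $\{a,b\}$ is a Kazhdan set for $G$, with constant $\kappa$.
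\end{theorem}
\begin{proof}
Let $\pi$ be such a representation. By Lemma~\ref{l:mautner}(1), the union of the spaces $H^{V_\Gamma}$, $\Gamma\in\mathcal C$, is dense in $H$. If $\xi\in H^{V_\Gamma}$, then $\pi(w)\xi\in H^{V_{w\Gamma}}$. For all but finitely many $w$, Proposition~\ref{p:orth} gives $P_\Gamma P_{w\Gamma}=0$, and hence $\langle\pi(w)\xi,\xi\rangle=0$. Fact~\ref{f:reg} yields the last two assertions.

The orbit of a non-separating curve is infinite. So the permutation representation on this orbit is a non-zero representation of $G$ without invariant vectors. It is subregular on $\F$, and hence faithful on $\F$.
\end{proof}

\subsection{Obstructions}

\begin{prop}\label{p:negative}
If a surface $S$ has a planar end that is not isolated, then $\PMap(S)$ does not have Property~(T).
\end{prop}
\begin{proof}
Put $G=\PMap(S)$. If $S$ has genus zero, fill in all its ends but four. This gives a continuous surjection from $G$ onto the pure mapping class group of the four-punctured sphere, which is free of rank two. So we may assume that the genus is positive.

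Let $y$ be a non-isolated planar end. Fill in the ends of a planar neighbourhood of $y$ with connected boundary. We get a surface $\widehat S$, a closed disk $D\subseteq\widehat S$, and a compact set $E\subseteq\Int D$ containing $y$, with $S=\widehat S\setminus E$. Elements of $G$ extend to $\widehat S$, fixing $E$ pointwise. For $z\in E$, choose a path $\gamma_z$ in $D$ from $y$ to $z$, and set
$$\delta_g(z)=[g\gamma_z-\gamma_z]\in H_1(\widehat S;\Z).$$
This depends only on $z$ and the class $g$, and we have $\delta_{gh}(z)=\delta_g(z)+g_*\delta_h(z)$. Take a sequence $z_k\in E\setminus\{y\}$ converging to $y$, and consider the increasing sequence of subgroups
$$U_k=\{g\in G:\delta_g(z_j)=0\text{ for all }j\geq k\}.$$

Each $U_k$ contains the stabilizer of $\partial D$, so it is open. Given $g$, for large $j$ we can choose $\gamma_{z_j}$ so close to $y$ that $g\gamma_{z_j}\subseteq D$. Hence $G=\bigcup_kU_k$.

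Each $U_k$ has infinite index. To see this, take an annulus in $\widehat S$ that contains $z_k$ but not $y$, and whose boundary curves $c,c'$ lie in $S$ and are non-separating. For $g=T_cT_{c'}^{-1}$ we have $\delta_{g^m}(z_k)=\pm m[c]$. These classes are pairwise distinct, whereas $h\mapsto\delta_h(z_k)$ is constant on left cosets of $U_k$.

It follows that $\bigoplus_k\ell^2(G/U_k)$ has no non-zero invariant vector. But every compact subset of $G$ lies in some $U_k$, and so fixes a unit vector of this representation.
\end{proof}

\begin{proof}[Proof of Theorem A]
The two descriptions in (2) agree by the classification of surfaces. Theorem~\ref{t:positive} shows that (2) implies (3), and Fact~\ref{f:reg} shows that (3) implies (1).

Suppose that (2) fails. If $S$ has at least two non-planar ends, then $\PMap(S)$ has a continuous homomorphism onto $\Z$ by \cite{APV}, so (1) fails. If $S$ has exactly one non-planar end, then some other end is planar and not isolated. If $S$ has none, then it has infinitely many ends, and by compactness one of them is not isolated. In these two cases Proposition~\ref{p:negative} applies.
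\end{proof}

\noindent\hrulefill

\section{Property (T) for complements of Cantor sets}\label{s:cantor}

Let $\Sigma=\overline\Sigma\setminus X$, where $\overline\Sigma$ is closed and $X$ is finite, and let $C\subseteq\Sigma$ be a Cantor set. Homeomorphisms of $\Sigma\setminus C$ extend to homeomorphisms of $\Sigma$ preserving $C$. This defines the forgetful homomorphism $\Map(\Sigma\setminus C)\to\Map(\Sigma)$, which is continuous and surjective. Let $N$ be its kernel.

Cantor sets in surfaces are tame; see \cite[Chapter~13]{Moi}. This means two things for us. A Cantor set can be covered by finitely many disjoint closed disks of arbitrarily small diameter, with boundaries avoiding it. Also, any two Cantor sets in the interior of a connected surface differ by a homeomorphism with compact support in that interior.

A \emph{Cantor disk} is a closed disk $D\subseteq\Sigma$ that meets $C$ and whose boundary avoids $C$. Let $N_D$ be the group of classes supported in $D$. By the Alexander trick, $N_D\leq N$. Any given curve in $\Sigma\setminus C$ is disjoint from all Cantor disks of small enough diameter, and hence is fixed by their groups. For a representation of $N$, we write $P_D$ for $P_{N_D}$.

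\subsection{A generating family of disks}
Take a simplicial triangulation of $\overline\Sigma$ whose $1$-skeleton avoids $X$, with at most one point of $X$ in each triangle. Thicken the $1$-skeleton into disks $B_v$ around the vertices and bands along the edges. For an edge $e=uv$, let $D_e$ be the union of $B_u$, $B_v$ and the band of $e$.

Call a Cantor set \emph{admissible} if it lies in $\bigcup_v\Int B_v$ and meets every $B_v$. By tameness, we may assume that $C$ is admissible. The $D_e$ are then Cantor disks.

Calegari and Chen \cite{CC} proved that a normal subgroup of $\Map(\Sigma\setminus C)$ that acts non-trivially on $C$ contains $N$. In particular, $N$ is the normal closure of the group of one Cantor disk. We need generation without conjugates.

\begin{lem}\label{l:gen}
The subgroups $N_{D_e}$ generate $N$.
\end{lem}
\begin{proof}
Let $N'$ be the subgroup that they generate. A \emph{move} from one admissible set to another is a homeomorphism, supported in some $D_e$, that carries the first set onto the second.

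We first check that a composition of moves from $C$ back to $C$ represents an element of $N'$. For each admissible $C'$, choose a homeomorphism $h_{C'}$ supported in $\bigcup_vB_v$ with $h_{C'}(C)=C'$, taking $h_C$ to be the identity. Let $g$ be a move from $C'$ to $C''$ supported in $D_e$. Then $h_{C''}^{-1}gh_{C'}$ preserves $C$, and it is supported in the disjoint union of $D_e$ and the remaining vertex disks. So it represents an element of $N'$. The claim follows by telescoping.

Now let $f$ represent an element of $N$. Cover $C$ by disjoint Cantor disks $d_1,\dots,d_m$. Take them so small that each $d_i$ and each $f(d_i)$ lies in the interior of a vertex disk, and that every vertex disk contains at least two of the $d_i$.

Consider the orientation-preserving embeddings of $\bigcup_id_i$ into $\bigcup_v\Int B_v$ whose image meets every $B_v$. The inclusion and the restriction of $f$ are two such embeddings. For an edge $uv$, a single move can rearrange the small disks lying in $B_u\cup B_v$ in any way, with any parametrizations, as long as $B_u$ and $B_v$ both remain occupied. In particular, we can exchange disks between adjacent vertices, and we can pass a disk to a neighbour from a vertex that holds at least two. Since the $1$-skeleton is connected, any two such embeddings differ by a composition of moves. So, modulo $N'$, we may assume that $f$ is the identity on every $d_i$.

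The map $f$ is isotopic to the identity in $\Sigma$. Apply the Birman sequence $m$ times. It shows that, relative to the $d_i$, the map $f$ is isotopic to a product of twists about the curves $\partial d_i$ and of pushes of a single disk $d_i$ along a loop in $\Sigma\setminus\bigcup_{l\neq i}d_l$. The twists are moves.

The complement of $\bigcup_eD_e$ in $\overline\Sigma$ consists of disks, each containing at most one point of $X$. So each of the loops can be homotoped into $\bigcup_eD_e$. It can then be cut into paths, each of which lies in one $D_e$ and has its endpoints in vertex disks. While $d_i$ travels along these paths the other small disks stay in place, so every $B_v$ remains occupied. Thus each push is a composition of moves, up to a power of the twist about $\partial d_i$. Hence $f$ represents an element of $N'$.
\end{proof}

\subsection{Orthogonality and free groups}
Both of the remaining lemmas use the following model. Let $Z=[0,1]\times[-1,1]$ be a Cantor disk with $C\cap Z=C_0\times\{0\}$. For $s<t$ in $[0,1]\setminus C_0$, let $N[s,t]$ be the group of classes supported in $[s,t]\times[-1,1]$. Making this rectangle thinner does not change the group.

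Let $f$ be an increasing homeomorphism of $[0,1]$ that preserves $C_0$ and is supported in $[s,t]$. Extend it by $f\times\mathrm{id}$ on $[0,1]\times[-\frac12,\frac12]$, and interpolate linearly to the identity on the top and bottom sides. We obtain $\tilde f\in N[s,t]$, which conjugates each $N[s',t']$ to $N[f(s'),f(t')]$. Moreover, if $p,q\in(s,t)\setminus C_0$ both have points of $C_0\cap(s,t)$ on either side, then some such $f$ sends $p$ to $q$.

\begin{lem}\label{l:commute}
In every representation of $N$, the projections $P_{D_e}$ commute pairwise.
\end{lem}
\begin{proof}
If two edges have no common vertex, their disks are disjoint and the groups commute. Let $e$ and $e'$ be distinct edges with a common vertex. By tameness, we can identify $D_e\cup D_{e'}$ with $Z$ in such a way that
$$V:=N_{D_e}=N[0,t_2]\quad\text{and}\quad U:=N_{D_{e'}}=N[t_1,1],$$
where $t_1<t_2$ and $C_0$ meets each of $(0,t_1)$, $(t_1,t_2)$ and $(t_2,1)$.

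Let $I=(\min C_0,t_1]\setminus C_0$, and let $R$ be the increasing union of the groups $N[s,1]$, $s\in I$. For each $s\in I$ there is an $f$ supported in $[0,t_2]$ with $f(t_1)=s$. Then $\tilde f\in V$ conjugates $U$ to $N[s,1]$. This is condition (i) of Lemma~\ref{l:criterion}.

As for (ii), we have $U\leq R$. Given $s\in I$, choose $s'\in I$ with $s'<s$ such that $C_0$ meets $(s',s)$. There is an $f$ supported in $[s',1]$ with $f(t_2)=s$. Then $\tilde f\in R$ conjugates $V$ to $N[0,s]$. As $s$ decreases to $\min C_0$, the group $N[0,s]$ is the group of a smaller and smaller Cantor disk, so it tends to $1$. By Mautner's lemma, $H^R\subseteq H^V$. Lemma~\ref{l:criterion} now shows that $P_U$ and $P_V$ commute.
\end{proof}

\begin{lem}\label{l:relative}
For each edge $e$ there are $a_e,b_e\in N$ such that, for every representation $\pi$ of $N$ and every vector $\xi$,
$$\kappa\norm{\xi-P_{D_e}\xi}\leq\max_{g\in\{a_e,b_e\}}\norm{\pi(g)\xi-\xi}.$$
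\end{lem}
\begin{proof}
Since $\F$ is free, the Schottky action lifts from $\T$ to $\R$. Identify $\R$ with $(\frac13,\frac23)$, and extend the action by the identity to $[0,1]$. There is an open interval whose translates are pairwise disjoint. Inside it choose a closed interval $J$, and choose a Cantor set $C_J\subseteq\Int J$. The closure $C_0$ of $\bigcup_wwC_J$ is an $\F$-invariant Cantor set in $(0,1)$, and it avoids $\partial J$.

Choose a Cantor disk that contains $D_e$ in its interior and contains points of $C\setminus D_e$. By tameness, applied in $D_e$ and in the surrounding annulus, we can identify this disk with $Z$ so that $C\cap Z=C_0\times\{0\}$ and $D_e=J\times[-\frac12,\frac12]$. Put $a_e=\tilde a$ and $b_e=\tilde b$. This defines a homomorphism $\F\to N$, under which $w$ carries $D_e$ to $wJ\times[-\frac12,\frac12]$. These disks are pairwise disjoint, so the corresponding projections $P_w$ commute.

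The lengths of the intervals $wJ$ tend to $0$. After thinning the disks, we see that any given curve is fixed by the groups of all but finitely many of them. By Lemma~\ref{l:mautner}(1), the product $\prod_{w\notin E}P_w$ tends strongly to $1$ as the finite set $E$ increases to $\F$. Hence
$$H=\bigoplus_{E\subseteq\F\text{ finite}}H_E,\qquad\text{where}\quad H_E=\Big(\prod_{w\in E}(1-P_w)\prod_{w\notin E}P_w\Big)H.$$

We have $\pi(w)H_E=H_{wE}$. Being torsion-free, $\F$ acts freely on its non-empty finite subsets. So the representation of $\F$ on $H_\emptyset^\perp$ is a multiple of the regular one. Apply Fact~\ref{f:reg}(1) to the component of $\xi$ in $H_\emptyset^\perp$. Since $H_\emptyset\subseteq H^{N_{D_e}}$, the norm of this component is at least $\norm{\xi-P_{D_e}\xi}$.
\end{proof}

\begin{proof}[Proof of Theorem B]
Let $m$ be the number of edges of the triangulation, and let $Q$ be the set of all the $a_e$ and $b_e$. By Lemmas~\ref{l:gen} and~\ref{l:commute}, we have $P_N=\prod_eP_{D_e}$ in every representation of $N$. With Lemma~\ref{l:relative}, this gives
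$$\norm{\xi-P_N\xi}\leq\sum_e\norm{\xi-P_{D_e}\xi}\leq\frac m\kappa\,\max_{g\in Q}\norm{\pi(g)\xi-\xi}.$$
So $Q$ is a finite Kazhdan set for $N$.

If the discrete group $\Map(\Sigma)$ has Property~(T), then $\Map(\Sigma\setminus C)$ has a finite Kazhdan set by Fact~\ref{f:ext}. The converse holds because Property~(T) passes to quotients.
\end{proof}

\noindent\hrulefill

\section{Special cases}\label{s:special}

We finish by spelling out what the two theorems say about some familiar surfaces.

\subsection*{The case of finitely many ends}
If $S$ has finitely many ends, then they are all isolated, and $\PMap(S)$ is an open normal subgroup of finite index in $\Map(S)$. So Theorem~A and Fact~\ref{f:ext} give the corollary stated in the introduction. For instance, the mapping class group of the Loch Ness monster with any finite number of punctures has a finite Kazhdan set. That of Jacob's ladder, which has two non-planar ends, does not have Property~(T).

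\subsection*{The case of infinitely many punctures}
Let $S=L\setminus X$, where $X$ is closed, discrete and infinite. Then $\Map(S)/\PMap(S)$ is the full symmetric group of $X$, which has a finite Kazhdan set \cite{Tsa}. By Theorem~A and Fact~\ref{f:ext}, so does $\Map(S)$.

\subsection*{The case of low genus}
If $\Sigma$ is a sphere with at most three punctures, then $\Map(\Sigma)$ is finite. For every other $\Sigma$ of finite type and genus at most two, a finite index subgroup of $\Map(\Sigma)$ maps onto a non-abelian free group. This follows by forgetting punctures, together with the Birman--Hilden homomorphism in genus two; see \cite{FM}. Hence, in genus at most two, $\Map(\Sigma\setminus C)$ has Property~(T) if and only if $\Sigma$ is a sphere with at most three punctures.

\subsection*{The case of the plane minus a Cantor set}
Let $G=\Map(\R^2\setminus C)$. Property~(T) implies that every continuous affine isometric action of $G$ on a Hilbert space has a fixed point \cite[Theorem~2.12.4]{BHV}. Mann \cite{Man} proved that every homomorphism from $G$ to a separable topological group is continuous. Therefore every affine isometric action of the \emph{abstract} group $G$ on a separable Hilbert space has a fixed point. In particular, every action of $G$ on a countable tree, or on a countable CAT(0) cube complex, has bounded orbits. This contrasts with its unbounded action on the hyperbolic ray graph \cite{Bav}.

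\noindent\hrulefill

\end{document}
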